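\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}
\title[Density Theorems in Banach Spaces]{The Density Theorems of Marstrand and Preiss in Finite-Dimensional Banach Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Preiss's theorem for every smooth norm on $\R^d$ with a positively curved unit sphere: a measure whose density exists and is positive and finite almost everywhere is rectifiable. We prove Marstrand's theorem, that the dimension of such a measure is an integer, for every norm on $\R^d$. We also extend Wilson's theorem on sets of density one to sets of lower density close to one, and to norms that are strictly convex on only part of the sphere.
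\end{abstract}
\maketitle

\section{Introduction}

By Lebesgue's theorem, a measurable subset of $\R^d$ fills nearly all of a small ball around almost any of its points. For objects of lower dimension, regular behavior of the mass of small balls is a strong geometric restriction. Let $X=(\R^d,\|\cdot\|)$ be a Banach space with closed balls $B(x,r)$. For a Radon measure $\mu$ and $s>0$, put
\begin{align*}
\Theta^s_*(\mu,x):=\liminf_{r\to0^+}\frac{\mu(B(x,r))}{(2r)^s},\qquad
\Theta^{*s}(\mu,x):=\limsup_{r\to0^+}\frac{\mu(B(x,r))}{(2r)^s},
\end{align*}
and write $\Theta^s(\mu,x)$ when the two agree. The densities of a set $E$ are those of $\HH^s|_E$.

Three classical theorems describe the Euclidean case. Marstrand \cite{Mar64} showed that a positive, finite density can exist on a set of positive measure only if $s$ is an integer. Marstrand \cite{Mar61} and Mattila \cite{Mat75} showed that sets of density one are rectifiable. Preiss \cite{Pre87} showed that the existence of a positive, finite density already implies rectifiability. Whether these theorems hold for other norms is a well-known problem; see \cite{DL08,JM}.

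Wilson \cite{Wil} extended the second theorem to strictly convex $X$: a set of finite $\HH^m$ measure is $m$-rectifiable exactly when its density is one almost everywhere. The first theorem was extended by Lorent \cite{Lor07} to polyhedral norms when $s\le2$, and by Del Nin and Merlo \cite{DM} to all norms in the plane. Bate \cite{Bat} proved the third for one-dimensional measures in a class of spaces that includes every $X$. He also showed that two-dimensional sets of density one in the infinite-dimensional space $\ell_1$ need not be rectifiable. Lorent \cite{Lor03} proved that locally $2$-uniform measures in $\ell_\infty^3$ are rectifiable. For $2\le m<d$, we know of no earlier proof of Preiss's theorem for a norm that does not come from an inner product.

For an integer $1\le m\le d$, we consider two conditions on $X$.
\begin{itemize}
\item[$(\mathrm C_m)$] The norm is $C^\infty$ away from $0$, and every $m$-dimensional subspace contains a nonzero point at which the Hessian of $\|\cdot\|^2$ is positive definite.
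\item[$(\mathrm S_m)$] Some relatively open subset of the unit sphere contains no line segment and meets every $m$-dimensional subspace.
\end{itemize}
Smooth norms whose unit sphere has positive Gauss curvature satisfy $(\mathrm C_m)$ for all $m$, and they are dense among all norms. Strictly convex norms satisfy $(\mathrm S_m)$ for all $m$. For $m\ge2$ both conditions allow flat faces, since curvature or strict convexity is needed only near one subspace of dimension $d-m+1$.

Our main result removes the assumption that the density equals one.

\begin{theorem}\label{thm:preiss}
If $X$ satisfies $(\mathrm C_m)$, there is $\delta=\delta(X,m)>0$ such that every Radon measure $\mu$ on $X$ with
\begin{align*}
0<\Theta^{*m}(\mu,x)\le(1+\delta)\Theta^m_*(\mu,x)<\infty\quad\text{for $\mu$-almost every }x
\end{align*}
is $m$-rectifiable. In particular, an $\HH^m$-measurable set $E$ with $\HH^m(E)<\infty$ is $m$-rectifiable if and only if $\Theta^m(E,x)$ exists for $\HH^m$-almost every $x\in E$.
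\end{theorem}

The integrality of the dimension requires no assumption on the norm.

\begin{theorem}\label{thm:marstrand}
Let $X$ be any finite-dimensional Banach space, and suppose that $s>0$ is not an integer. There is $\delta=\delta(X,s)>0$ such that, for every Radon measure $\mu$ on $X$, the set where $0<\Theta^{*s}(\mu,x)\le(1+\delta)\Theta_*^s(\mu,x)<\infty$ is $\mu$-null.
\end{theorem}

The third result needs no smoothness and contains the theorem of \cite{Wil}.

\begin{theorem}\label{thm:one}
If $X$ satisfies $(\mathrm S_m)$, there is $\delta=\delta(X,m)>0$ such that the following are equivalent for every $\HH^m$-measurable $E\subset X$ with $\HH^m(E)<\infty$:
\begin{enumerate}
\item $E$ is $m$-rectifiable;
\item $\Theta^m(E,x)=1$ for $\HH^m$-almost every $x\in E$;
\item $\Theta^m_*(E,x)\ge1-\delta$ for $\HH^m$-almost every $x\in E$.
\end{enumerate}
\end{theorem}

We do not settle rectifiability for all norms. For instance, when $m<d$, the space $\ell^d_\infty$ satisfies neither condition, and $\ell_p^d$ with $p\neq2$ does not satisfy $(\mathrm C_m)$.

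The Euclidean proofs of the first and third classical theorems expand $|x-y|^2$ as a polynomial, and the main difficulty is to do without this. For Theorem \ref{thm:marstrand} we average subgradients of the norm against a uniform measure. The average plays the role of the barycenters in \cite{Mar64,DM}. Its vanishing produces a divergence-free matrix field of trace $s$, which we blow up in the manner of \cite{AS,DDG}.

For Theorem \ref{thm:preiss} we show that a nearly flat uniform measure is flatter at a smaller scale. We expand a radial kernel in the directions transverse to the approximating plane, as Pigati \cite{Pig} does for the Euclidean Gaussian. We then take a high-order difference in the radius, which cancels the linear terms. This can be seen as an integrated form of the small-radius expansions of Kowalski and Preiss \cite{KP}. The remaining quadratic form has no evident sign. However, uniformity also imposes a linear constraint, and under that constraint Pr\'ekopa's theorem makes the form positive.

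Section \ref{s:prelim} contains definitions and compactness results, and Section \ref{s:main} studies uniform measures. Section \ref{s:proj} gives a projection argument that turns flatness into rectifiability. The three theorems are proved in Section \ref{s:conc}.

\section{Preliminaries}\label{s:prelim}

Balls, distances and diameters refer to $\|\cdot\|$, while $|\cdot|$ is an auxiliary Euclidean norm. We write $N(A,r):=\{x:\dist(x,A)<r\}$, and $G(d,m)$ for the set of $m$-dimensional subspaces. Hausdorff measure is defined by the sums $\sum_i(\diam U_i)^s$. A measure is \emph{$m$-rectifiable} if it is absolutely continuous with respect to $\HH^m$ and is carried by countably many Lipschitz images of subsets of $\R^m$. A set $E$ is $m$-rectifiable if $\HH^m|_E$ is. Closed sets \emph{converge} if their distance functions converge locally uniformly.

We use the following known results.

\begin{theorem}\label{thm:known}
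Let $E\subset X$ be $\HH^m$-measurable with $\HH^m(E)<\infty$. At $\HH^m$-almost every $x\in E$ we have $2^{-m}\le\Theta^{*m}(E,x)\le1$ and
\begin{align*}
\limsup_{T\ni x,\ \diam T\to0}\frac{\HH^m(E\cap T)}{(\diam T)^m}\le1
\end{align*}
\cite[2.10.17--2.10.19]{Fed}. If $E$ is $m$-rectifiable, then $\Theta^m(E,x)=1$ at $\HH^m$-almost every $x\in E$ \cite{Kir}.
\end{theorem}

\begin{theorem}[Pr\'ekopa \cite{Prek}]\label{thm:prekop}
If $F\geq0$ is log-concave and compactly supported on $\R^k\times\R^l$, then $w\mapsto\int F(v,w)\,dv$ is log-concave.
\end{theorem}

\begin{definition}
A Radon measure $\nu$ is \emph{$s$-uniform} if $0\in\spt\nu$ and $\nu(B(a,r))=r^s$ for all $a\in\spt\nu$ and $r>0$. It is \emph{strongly} $s$-uniform if also $\nu(T)\le(\frac12\diam T)^s$ for every compact $T$.

A closed set $G$ is \emph{$(\delta,R)$-almost uniform} for $\mu$ if
\begin{align*}
(1-\delta)r^s\le\mu(B(a,r))\le(1+\delta)r^s\qquad(a\in G,\ 0<r\le R).
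\end{align*}
It is \emph{strongly} so if also $\mu(T)\le(1+\delta)(\frac12\diam T)^s$ for all Borel sets $T$ that meet $G$ and have $\diam T\le R$.
\end{definition}

\begin{lemma}\label{lem:compact}
Let $G_k\ni0$ be $(\delta_k,R_k)$-almost uniform for $\mu_k$. Suppose that $\delta_k\to0$, $R_k\to\infty$ and $\mu_k(B(0,R_k)\setminus G_k)\to0$. Along a subsequence, $\mu_k$ converges weakly to an $s$-uniform measure $\nu$, and $G_k\to\spt\nu$. If the $G_k$ are strongly almost uniform, then $\nu$ is strongly $s$-uniform.
\end{lemma}

\begin{proof}
The masses are locally bounded, so we may assume that $\mu_k\to\nu$. If $a$ is a subsequential limit of points $a_k\in G_k$, comparison with the balls $B(a_k,r\pm\varepsilon)$ gives $\nu(B(a,r))=r^s$. In particular $a\in\spt\nu$. Conversely, a bounded open set of positive $\nu$ measure meets $G_k$ for all large $k$. This proves the first assertion. For the second, apply the diameter bound to $N(T,\varepsilon)$, where $\nu(T)>0$, and let $k\to\infty$ and then $\varepsilon\to0$.
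\end{proof}

Write $\mu_{a,r}(A):=r^{-s}\mu(a+rA)$. The \emph{tangents} of $\mu$ at $a$ are the weak limits of $\mu_{a,r_k}$ with $r_k\to0$. By the lemma, the $s$-uniform measures form a compact class. Their tangents at points of the support exist and are $s$-uniform.

Let $G$ be almost uniform with $\mu(G)>0$. By the differentiation theorem, $\mu(B(a,r)\setminus G)=o(r^s)$ for almost every $a\in G$. By Egorov's theorem this holds uniformly on a compact set $G_1\subset G$ of positive measure, which we call a \emph{core} of $G$. Applying Lemma \ref{lem:compact} to a sequence of rescaled counterexamples gives the following.

\begin{corollary}\label{cor:close}
For every $\gamma>0$ there is $\delta>0$ with the following property. If $G$ is $(\delta,R)$-almost uniform and has a core $G_1$, there is $r_0>0$ such that, for all $a\in G_1$ and $r<r_0$, some $s$-uniform measure $\nu$ satisfies
\begin{align*}
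\big|\dist(x,(G-a)/r)-\dist(x,\spt\nu)\big|<\gamma\qquad\text{for }x\in B(0,1/\gamma).
\end{align*}
If $G$ is strongly almost uniform, $\nu$ can be taken strongly $s$-uniform.
\end{corollary}

\begin{definition}
For a closed set $S$, a point $a\in S$ and $r>0$, put
\begin{align*}
\beta_S(a,r):=\min_{V\in G(d,m)}\ \sup_{x\in S\cap B(a,r)}\frac{\dist(x,a+V)}{r}.
\end{align*}
We call $S$ \emph{$\varepsilon$-flat at $(a,r)$} if, for some $V\in G(d,m)$,
\begin{align*}
S\cap B(a,r)\subset N(a+V,\varepsilon r)\quad\text{and}\quad(a+V)\cap B(a,r)\subset N(S,\varepsilon r).
\end{align*}
\end{definition}

\begin{lemma}\label{lem:holes}
For every $\varepsilon>0$ there is $\varepsilon'>0$ such that the following holds. Let $S$ be the support of an $m$-uniform measure, $a\in S$ and $V\in G(d,m)$. If $S\cap B(a,2r)\subset N(a+V,\varepsilon'r)$, then $(a+V)\cap B(a,r)\subset N(S,\varepsilon r)$.
\end{lemma}

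\begin{proof}
Otherwise compactness gives an $m$-uniform measure $\nu$, with support $S$, and a plane $V$, such that $S\cap\operatorname{int}B(0,2)\subset V$ and $S$ misses a point of $V\cap B(0,1)$. Let $\mathcal L_V$ be Lebesgue measure on $V$, normalized by $\mathcal L_V(B(0,1))=1$. Differentiation gives $\nu=\mathcal L_V|_S$ in $\operatorname{int}B(0,2)$. Hence $\nu(B(0,1))<1$, a contradiction.
\end{proof}

\section{Main Arguments}\label{s:main}

\subsection{Flat pieces for an arbitrary norm}

\begin{proposition}\label{prop:flat}
Let $X$ be arbitrary and let $\nu$ be $s$-uniform. Then $s$ is an integer, and there are $b_k\in\spt\nu$ and $t_k\to0$ such that the sets $(\spt\nu-b_k)/t_k$ converge to an $s$-dimensional subspace.
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the set of all weak limits of sequences $\nu_{b_k,t_k}$ with $b_k\in\spt\nu$ and $t_k\to0$. By Lemma \ref{lem:compact} and a diagonal argument, $\mathcal F$ is a nonempty family of $s$-uniform measures. It contains every tangent of each of its members at a point of the support.

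Let $Y$ be a subspace of least dimension that carries a member of $\mathcal F$. Among the members carried by $Y$, choose $\lambda$ so that it is invariant under translation by a subspace $V$ of greatest dimension. Tangents of $\lambda$ are carried by $Y$ and invariant under $V$. By our choices, none of them is carried by a proper subspace of $Y$, and none is invariant under a subspace larger than $V$.

We now work in $Y$. Let $\ell_x\in Y^*$ be the subgradient of the norm at $x$ of least Euclidean length. The map $x\mapsto\ell_x$ is Borel and odd, with $\|\ell_x\|\le1$ and $\ell_x(x)=\|x\|$. Put $k_t(x):=e^{-\|x\|/t}/(\Gamma(s+1)t^s)$. For $a\in\spt\lambda$, uniformity gives
\begin{align}\label{eq:moments}
\int k_t(x-a)\,d\lambda(x)=1,\qquad\int k_t(x-a)\frac{\|x-a\|}{t}\,d\lambda(x)=s.
\end{align}

We first show that, for each $t>0$,
\begin{align}\label{eq:bary}
p_t(a):=\int k_t(x-a)\,\ell_{x-a}\,d\lambda(x)=0\qquad\text{for $\lambda$-almost every }a.
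\end{align}
Let $a,b\in\spt\lambda$ with $\|b-a\|\le t$. We have $\|x-b\|\ge\|x-a\|-\ell_{x-a}(b-a)$, and $e^y\le1+y+y^2$ for $|y|\le1$. Therefore
\begin{align*}
1=\int k_t(x-b)\,d\lambda(x)\le1+\frac{p_t(a)(b-a)}t+\frac{\|b-a\|^2}{t^2}.
\end{align*}
Combining this with the same inequality for $a$ and $b$ exchanged, we get
\begin{align*}
|p_t(a)(b-a)|\le\big(\|p_t(a)-p_t(b)\|+\|b-a\|/t\big)\|b-a\|.
\end{align*}
If $a$ is a Lebesgue point of $p_t$ with respect to $\lambda$, it follows that $\int_{B(a,r)}|p_t(a)(b-a)|\,d\lambda(b)=o(r^{s+1})$. Every tangent at $a$ is then carried by $\ker p_t(a)$. This forces $p_t(a)=0$ and proves \eqref{eq:bary}.

Next define linear maps $A_t(a):Y\to Y$ by
\begin{align*}
A_t(a)y:=\int k_t(x-a)\,\ell_{x-a}(y)\,\frac{x-a}t\,d\lambda(x).
\end{align*}
By \eqref{eq:moments}, $\|A_t(a)\|\le s$ and $\tr A_t(a)=s$. Let $y\in V$. On every line parallel to $y$, the derivative of the norm in the direction $y$ equals $\ell_x(y)$ at almost every $x$. Since $\lambda$ is invariant in this direction, integration along these lines gives
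\begin{align*}
0=\int\partial_y\big[k_t(x-a)(x-a)\big]\,d\lambda(x)=y-A_t(a)y.
\end{align*}
Let $A$ be a weak-$*$ limit of $A_t$ in $L^\infty(\lambda)$ along a sequence $t\to0$. Then $\tr A=s$ and $A|_V=\mathrm{id}$ almost everywhere.

Let $\psi\in C_c^\infty(Y)$ and $y\in Y$. Since $\ell$ is odd, \eqref{eq:bary} yields
\begin{align*}
\iint k_t(x-a)\,\ell_{x-a}(y)\,\frac{\psi(x)-\psi(a)}t\,d\lambda(x)\,d\lambda(a)=-\frac2t\int\psi(a)\,p_t(a)(y)\,d\lambda(a)=0.
\end{align*}
The remainder $\psi(x)-\psi(a)-D\psi(a)(x-a)$ is $O(\|x-a\|^2)$, and it vanishes unless $x$ or $a$ lies in $\spt\psi$. So the left side equals $\int D\psi\,(A_ty)\,d\lambda+O(t)$. In the limit,
\begin{align*}
\int D\psi\,(Ay)\,d\lambda=0.
\end{align*}

Rescale this identity at a Lebesgue point $a$ of $A$ at which $\tr A(a)=s$ and $A(a)|_V=\mathrm{id}$. Every tangent $\lambda'$ at $a$ satisfies $\int D\psi\,(A(a)y)\,d\lambda'=0$ for all $\psi$ and $y$. That is, $\lambda'$ is invariant under the range of $A(a)$. This range contains $V$, so it equals $V$. Thus $A(a)$ is a projection onto $V$, and $s=\tr A(a)=\dim V$.

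Finally, $\lambda$ is the product of Lebesgue measure on $V$ and a Radon measure on a complement of $V$. Hence $\lambda(B(0,r)\cap V)=cr^s$ for all $r$, and $\lambda(B(0,r)\setminus V)=o(r^s)$ as $r\to0$. Uniformity gives $c=1$, and then $\spt\lambda=V$.
\end{proof}

\subsection{Reflections}

The next proof starts from the two-ball argument of Marstrand and Mattila, which is also the basis of \cite{Wil}. Proposition \ref{prop:flat} allows us to use it with only an open set of good directions.

\begin{proposition}\label{prop:reflect}
Assume $(\mathrm S_m)$. The support $S$ of a strongly $m$-uniform measure is an $m$-dimensional subspace.
\end{proposition}

\begin{proof}
Let $\Omega$ be the set in $(\mathrm S_m)$, and let $\mathcal C$ be the open cone $\{tx:x\in\Omega,\ t\ne0\}$. Take $a,b\in S$ with $r:=\|a-b\|>0$. For small $t>0$, the set $(S\cap B(a,r-2t))\cup B(b,t)$ has measure $(r-2t)^m+t^m$. Its diameter therefore exceeds $2(r-2t)$, and a pair of points so far apart has one point in each ball. Letting $t\to0$, we find $c\in S$ with $\|c-a\|\le r$ and $\|c-b\|=2r$. The segment from $(a-b)/r$ to $(c-a)/r$ then lies in the unit sphere. If $a-b\in\mathcal C$, this segment must be a single point. Hence
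\begin{align}\label{eq:reflect}
a,b\in S,\quad a-b\in\mathcal C\quad\Longrightarrow\quad2a-b\in S.
\end{align}

Let $(S-b_k)/t_k\to V$ be as in Proposition \ref{prop:flat}. Since $V$ meets $\mathcal C$, so does $S-S$. After a translation we may assume that $0,z\in S$ with $z\in\mathcal C$. By \eqref{eq:reflect}, $\mathbb Zz\subset S$. Given any $b,y\in S$ and a large integer $j$, reflect $y$ successively in $jz$, $b$ and $-jz$. The three differences involved are $jz-y$, $b+y-2jz$ and $jz-2b-y$, and all of them lie in $\mathcal C$. The resulting point $-2b-y$ is therefore in $S$. Taking $b=0$ gives $S=-S$. It follows that $S$ is invariant under translation by $\pm2b$ for every $b\in S$.

The translations preserving $S$ form a closed group. For each $v\in V$, this group contains vectors of the form $2t_kv+o(t_k)$, so it contains $V$. If some $b\in S$ were outside $V$, then $S\supset V+2\mathbb Zb$. For large $R$, the ball $B(0,R)$ would then contain at least $cR^{m+1}$ disjoint unit balls centered in $S$, contrary to uniformity. Thus $S=V$.
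\end{proof}

\subsection{The geometry of the unit ball near a plane}

For the rest of this section, assume $(\mathrm C_m)$ with $m<d$. Fix a smooth, nonincreasing, log-concave function $\Phi$ on $[0,\infty)$ that equals $1$ near $0$ and vanishes exactly on $[1,\infty)$. The kernel $K(x):=\Phi(\|x\|)$ is smooth, even and log-concave.

For $V\in G(d,m)$, define
\begin{align*}
Px:=-\Big(\int_VK(y)\,dy\Big)^{-1}\int_V(DK(y)x)\,y\,dy.
\end{align*}
Integration by parts shows that $P$ is a projection onto $V$. It depends continuously on $V$. Put $W:=\ker P$, and write points of $X$ as $(v,w)\in V\oplus W$. After multiplying the Euclidean norm by a constant, we may assume that $|v|+|w|\le\|(v,w)\|$ for every choice of $V$.

For a symmetric operator $M$ on $W$, write $M[w]:=w\cdot Mw$. Expand
\begin{align*}
K(v,w)=K_0(v)+K_1(v)\cdot w+\tfrac12K_2(v)[w]+O(|w|^3).
\end{align*}
All terms vanish for $|v|>1$. The kernels $K_0$ and $K_2$ are even, and $K_1$ is odd. By oddness and the choice of $W$,
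\begin{align}\label{eq:K1}
\text{the moments of $K_1$ of orders $0$, $1$ and $2$ vanish.}
\end{align}
We use the Fourier transform $\widehat f(\zeta):=\int_Vf(y)e^{-i\zeta\cdot y}\,dy$. For an integer $n\ge1$, put
\begin{align*}
q(\zeta):=-\int_V(1-\cos(\zeta\cdot y))^nK_2(y)\,dy.
\end{align*}

\begin{lemma}\label{lem:positive}
The operator $-\int K_2$ is positive definite, uniformly in $V$. Moreover, there are $c,\Lambda>0$, depending on $n$ but not on $V$, such that for all $\zeta\in V\setminus\{0\}$ and $w\in W$,
\begin{align*}
c|w|^2\le\frac{q(\zeta)[w]}{\min(1,|\zeta|)^{2n}}+\Lambda\,\mathbf 1_{\{|\zeta|\le\Lambda\}}\int_1^2\big|\widehat{K_1}(t\zeta/|\zeta|)\cdot w\big|^2\,\frac{dt}t.
\end{align*}
\end{lemma}

\begin{proof}
Choose $v_0\in V$ as in $(\mathrm C_m)$. Let $\psi\ge0$ be smooth, even and $0$-homogeneous on $X\setminus\{0\}$, positive at $v_0$, and supported in a narrow cone around $\pm v_0$. For small $\varepsilon>0$, the function $\|(v,w)\|^2-\varepsilon\psi(v,w)|w|^2$ is still convex and positive away from $0$. It is therefore the square of a norm $\|\cdot\|_\varepsilon$. By Theorem \ref{thm:prekop}, the even function $w\mapsto\int\Phi(\|(v,w)\|_\varepsilon)\,dv$ has a maximum at $0$. Its second derivative there gives
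\begin{align*}
\int K_2(v)[w]\,dv+\varepsilon|w|^2\int\psi(v)\frac{|\Phi'(\|v\|)|}{\|v\|}\,dv\le0.
\end{align*}
So $-\int K_2$ is positive definite. Uniformity in $V$ follows from the compactness of $G(d,m)$.

As $|\zeta|\to\infty$, $q(\zeta)$ tends to a positive multiple of $-\int K_2$, uniformly in $V$. This proves the inequality for $|\zeta|$ larger than some $\Lambda_0$.

Now write $\zeta=\lambda\xi$ with $|\xi|=1$ and $\lambda\le\Lambda_0$, and take $|w|=1$. The quotient $q(\lambda\xi)[w]/\lambda^{2n}$ extends continuously to $\lambda=0$, and the parameters $(V,\lambda,\xi,w)$ then range over a compact set. It suffices to show that this quotient is positive whenever $\widehat{K_1}(t\xi)\cdot w=0$ for all $t\in[1,2]$.

Under that assumption, consider
\begin{align*}
F(x,y):=\int_{\{v\in V:\ \xi\cdot v=x\}}K(v,yw)\,dv\qquad(x,y\in\R).
\end{align*}
The Fourier transform of $x\mapsto\partial_yF(x,0)$ is the entire function $t\mapsto\widehat{K_1}(t\xi)\cdot w$. Hence $\partial_yF(x,0)=0$ for all $x$. Since $F$ is log-concave by Theorem \ref{thm:prekop}, we get $M(x):=-\partial_y^2F(x,0)\ge0$ wherever $F(x,0)>0$. Where $F(x,0)=0$, all derivatives of $K$ vanish on the slice, and $M(x)=0$. Also $M$ is continuous, and $\int M=-\int K_2[w]>0$. Therefore
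\begin{align*}
\frac{q(\lambda\xi)[w]}{\lambda^{2n}}=\int_\R\Big(\frac{1-\cos\lambda x}{\lambda^2}\Big)^nM(x)\,dx>0.
\end{align*}
This includes $\lambda=0$, where the weight is $(x^2/2)^n$.
\end{proof}

\subsection{Improvement of flatness}

We come to the main step in the proof of Theorem \ref{thm:preiss}.

\begin{proposition}\label{prop:improve}
For every $\varepsilon>0$ there are $\eta_0,\theta_0\in(0,1)$, with $\eta_0<\varepsilon\theta_0$, such that the support $S$ of any $m$-uniform measure satisfies
\begin{align*}
\beta_S(0,1)\le\eta_0\quad\Longrightarrow\quad\beta_S(0,\theta_0)\le\eta_0/10.
\end{align*}
\end{proposition}

\begin{proof}
Let $C_0=C_0(X,m)$ be large and let $\eta>0$ be small. Put
\begin{align*}
\tau:=\eta^{1/(12(m+4))},\qquad r:=\tau^{1/(48(m+2))},\qquad\theta:=r^3,
\end{align*}
and fix an integer $n=n(m)$ such that $r^n\le\eta^3$. Suppose that, for some $V$, we have $|w|\le\eta$ on $S\cap B(0,C_0)$. We will prove that
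\begin{align}\label{eq:goal}
\beta_S(0,\theta)\le Cr\eta.
\end{align}
After a dilation, this gives the proposition with $\eta_0=\eta/C_0$ and $\theta_0=\theta/C_0$, once $\eta$ is small enough. Constants below depend only on $X$, $m$ and fixed smooth functions, and never on $\eta$, $V$ or the measure.

Replace $S$ by $S\cap B(0,C_0)$. Let $\nu$ be the restriction of the uniform measure to this set, multiplied by the Lebesgue measure of $V\cap B(0,1)$. On $V$ we consider the measures
\begin{align*}
\rho:=P_\#\nu,\qquad e:=\rho-dv,\qquad U:=P_\#(w\,\nu).
\end{align*}
Write $D_t:=\{v\in V:|v|\le t\}$ and $f_t(v):=t^{-m}f(v/t)$, and abbreviate $(K_i)_t$ to $K_{i,t}$. We have $|U|\le\eta\rho$, and $\rho(v+D_t)\le Ct^m$ for $t\ge\eta$. Moreover,
\begin{align}\label{eq:net}
\text{every $v\in D_7$ lies within $C\eta$ of $P(S)$.}
\end{align}
To see this, start from $a=0$. As long as $\|v-Pa\|\ge C\eta$, Lemma \ref{lem:holes} at the scale $\|v-Pa\|$ supplies a new point of $S$, near $a+(v-Pa)$, for which this distance is at most half as large. All the balls used stay in $B(0,C_0)$ if $C_0$ is large.

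Let $(v,w)\in S$ with $v\in D_8$, and let $\eta\le t\le1$. Uniformity says that
\begin{align*}
t^{-m}\int K\Big(\frac{v'-v}t,\frac{w'-w}t\Big)\,d\nu(v',w')=\int K_0.
\end{align*}
Put $H_t:=K_{0,t}*e-t^{-1}K_{1,t}*U$. Taylor expansion in the second variable gives
\begin{align}\label{eq:taylor}
H_t(v)+\frac{w}{t}\cdot(K_{1,t}*e)(v)+\frac1{2t^2}\int K_{2,t}(v'-v)[w'-w]\,d\nu(v',w')=O\big((\eta/t)^3\big).
\end{align}

\smallskip
\emph{Step 1: the projected measure is close to Lebesgue measure.}
By \eqref{eq:taylor}, $K_{0,t}*e=O(\eta/t)$ on $P(S)\cap D_8$. This function is $(C/t)$-Lipschitz, so by \eqref{eq:net} the same bound holds on $D_7$. Let $f\in C_c^\infty(D_1)$ and $\eta\le t'\le t$. Since $K_0$ is even, on $D_6$ we have
\begin{align*}
\Big(\int K_0\Big)f_t*e=f_t*K_{0,t'}*e+O\big((t'/t)^2\|f\|_{C^2}\big).
\end{align*}
The choice $t'=t(\eta/t)^{1/3}$ gives
\begin{align}\label{eq:first}
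|f_t*e|\le C(\eta/t)^{2/3}\|f\|_{C^2}\quad\text{on }D_6.
\end{align}
In particular, by a partition of unity, $|\int\phi\,de|\le C\eta^{2/3}\|\phi\|_{C^2}$ for $\phi\in C_c^\infty(D_5)$.

Inserting \eqref{eq:first} into \eqref{eq:taylor}, we find $H_t=O((\eta/t)^{5/3})$ on $P(S)\cap D_6$. Also $|\nabla H_t|\le Ct^{-1}(\eta/t)^{2/3}$ on $D_6$. By \eqref{eq:net},
\begin{align}\label{eq:H}
|H_t|\le C(\eta/t)^{5/3}\quad\text{on }D_5.
\end{align}
For $\phi\in C_c^\infty(D_4)$ we have
\begin{align*}
\int\phi H_t\,dv=\int K_{0,t}*\phi\,de+t^{-1}\int(K_{1,t}*\phi)\cdot dU.
\end{align*}
Here $K_{0,t}*\phi-(\int K_0)\phi$ has $C^2$ norm at most $Ct^2\|\phi\|_{C^4}$, and $|K_{1,t}*\phi|\le Ct^3\|\phi\|_{C^3}$ by \eqref{eq:K1}. Taking $t=\eta^{1/4}$, we obtain
\begin{align*}
\Big|\int\phi\,de\Big|\le C\big((\eta/t)^{5/3}+t^2\eta^{2/3}+t^2\eta\big)\|\phi\|_{C^4}\le C\eta^{7/6}\|\phi\|_{C^4}.
\end{align*}
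By the choice of $\tau$, this implies
\begin{align}\label{eq:e}
\Big|\int\phi\,de\Big|\le C\eta\tau\cdot\tau^{m+4}\|\phi\|_{C^4}\qquad(\phi\in C_c^\infty(D_4)).
\end{align}

Now let $\tau\le t\le1$ and put $h_t:=t^2H_t$. By \eqref{eq:e}, $f_t*e=O(\eta\tau)$ on $D_3$ for each fixed $f\in C_c^\infty(D_1)$. Together with \eqref{eq:H}, this gives
\begin{align}\label{eq:constraint}
|K_{1,t}*U|\le C\eta\tau,\qquad|D^kh_t|\le C_k\eta\,t^{1-k}\qquad\text{on }D_3.
\end{align}
For $(v,w)\in S$ with $v\in D_3$, equation \eqref{eq:taylor} becomes
\begin{align}\label{eq:point}
h_t(v)+\frac12\int K_{2,t}(v'-v)[w'-w]\,d\nu(v',w')=O(\eta^2\tau).
\end{align}

\smallskip
\emph{Step 2: cancellation of the linear terms.}
Fix $\phi\in C_c^\infty(D_2)$. By \eqref{eq:e} and \eqref{eq:constraint}, $\int\phi h_t\,d\rho=p(t)+O(\eta^2\tau)$, where
\begin{align*}
p(t):=\int\phi h_t\,dv=t^2\iint\phi(v-ty)K_0(y)\,dy\,de(v)+t\int\Big(\int\phi(v-ty)K_1(y)\,dy\Big)\cdot dU(v).
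\end{align*}
The last expression is a smooth, even function of $t\in[-1,1]$. It vanishes at $0$, and its derivatives are bounded independently of $\eta$.

Define numbers $c_j$ by
\begin{align*}
(1-\cos x)^n=\sum_{j=1}^nc_j(1-\cos jx).
\end{align*}
Taking means shows that $\sum_jc_j>0$. Expanding at $x=0$ shows that $\sum_jc_jj^{2i}=0$ for $1\le i<n$. Hence $\sum_jc_jp(jr)=O(r^{2n})$. Put
\begin{align*}
L:=-\sum_{j=1}^nc_jK_{2,j},\qquad\bar L:=\int L.
\end{align*}
Then $\bar L$ is positive definite by Lemma \ref{lem:positive}, and $\bar L-\widehat L=q$. Since $q(\zeta)=O(|\zeta|^{2n})$, the moments of $L$ of orders $1,\dots,2n-1$ vanish.

Integrate \eqref{eq:point} against $\phi(v)\,d\nu$ for $t=jr$, and sum with the coefficients $c_j$. This gives
\begin{align*}
\iint\phi(v)\,L_r(v'-v)[w'-w]\,d\nu(v',w')\,d\nu(v,w)=O(\eta^2\tau).
\end{align*}
By \eqref{eq:e} and the vanishing moments, $L_r*\rho=\bar L+O(\tau)$ on $D_2$, and $L_r*(\phi\rho)=\phi\bar L+O(\tau)$ everywhere. Expanding the square therefore yields
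\begin{align}\label{eq:quad}
\int\phi(v)\big(\bar L[w]-w\cdot(L_r*U)(v)\big)\,d\nu(v,w)=O(\eta^2\tau).
\end{align}

\smallskip
\emph{Step 3: the normalized height is close in $L^2$ to a smooth function.}
Fix an even function $\varphi\ge0$ in $C_c^\infty(D_1)$ with integral one, and put $u:=\eta^{-1}\varphi_\tau*U$. Then $|u|\le C$. For Lipschitz $f:V\to W$ we have
\begin{align}\label{eq:moll}
\int f\cdot u\,dv=\int f(v)\cdot\frac w\eta\,d\nu+O(\tau\operatorname{Lip}f),\qquad L_r*u=\eta^{-1}L_r*U+O(\tau/r).
\end{align}
Since $\varphi_\tau*\rho=1+O(\tau)$ on $D_2$, the Cauchy--Schwarz inequality gives
\begin{align*}
\int\phi\,\bar L[u]\,dv\le\int\phi(v)\,\bar L[w/\eta]\,d\nu+C\tau\qquad\text{if }\phi\ge0.
\end{align*}
Let $Tf:=\bar Lf-L_r*f$, the Fourier multiplier with symbol $q(r\zeta)$. From the last two displays, \eqref{eq:quad} and \eqref{eq:constraint}, we obtain, for each fixed $\chi\in C_c^\infty(D_2)$,
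\begin{align}\label{eq:two}
\int\chi^2\,u\cdot Tu\,dv\le C\tau/r,\qquad|\chi\,(K_{1,t}*u)|\le C\tau\quad(\tau\le t\le1).
\end{align}

To move the cutoff inside these operators, put
\begin{align*}
\omega(\zeta):=\min(1,r|\zeta|+r^{1/2})^n,\qquad\|f\|_\omega:=\|\omega\widehat f\|_{L^2}.
\end{align*}
Note that $\omega(\zeta')\le(1+|\zeta-\zeta'|)^n\omega(\zeta)$. Suppose that a multiplier $b(D)$ has a symbol with $|\nabla b|\le\lambda\omega^i$, where $i$ is $0$ or $2$. Then
\begin{align*}
|b(\zeta)-b(\zeta')|\le\lambda(1+|\zeta-\zeta'|)^{2n+1}\omega(\zeta)^{i-1}\omega(\zeta').
\end{align*}
On the Fourier side, the commutator $[b(D),\chi]$ has kernel $(2\pi)^{-m}(b(\zeta)-b(\zeta'))\widehat\chi(\zeta-\zeta')$. Young's inequality thus gives
\begin{align}\label{eq:comm}
\big\|\omega^{1-i}\,\big([b(D),\chi]f\big)^\wedge\big\|_{L^2}\le C\lambda\|f\|_\omega.
\end{align}
Since $|\nabla q(\zeta)|\le C\min(1,|\zeta|)^{2n-1}$, this applies to $b(\zeta)=q(r\zeta)$ with $i=2$ and $\lambda=Cr^{1/2}$. It applies to $b(\zeta)=\widehat{K_1}(t\zeta)$ with $i=0$ and $\lambda=Ct$.

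Let $\chi'\in C_c^\infty(D_2)$ equal $1$ near $\spt\chi$, and let $t\in I:=[r/\Lambda,2r^{1/2}]$. For small $\eta$ we have $I\subset[\tau,1]$, and both operators have kernels supported so near the origin that
\begin{align*}
b(D)(\chi u)=\chi\,b(D)u+[b(D),\chi](\chi'u).
\end{align*}
By \eqref{eq:two} and \eqref{eq:comm},
\begin{align*}
\int\chi u\cdot T(\chi u)\,dv&\le C\tau/r+Cr^{1/2}\|\chi u\|_\omega\|\chi'u\|_\omega,\\
\|K_{1,t}*(\chi u)\|_\omega&\le C\tau+Ct\|\chi'u\|_\omega.
\end{align*}

For $|\zeta|\ge r^{-1/2}$, apply Lemma \ref{lem:positive} at the frequency $r\zeta$ to the real and imaginary parts of $\widehat{\chi u}(\zeta)$. The two inequalities can be added because $q$ is real and symmetric and $\widehat{K_1}$ is purely imaginary. In this range $\omega(\zeta)^2$ is comparable to $\min(1,r|\zeta|)^{2n}$, and $[1/|\zeta|,2/|\zeta|]\subset I$ whenever $r|\zeta|\le\Lambda$. For $|\zeta|<r^{-1/2}$, both $\omega(\zeta)^2$ and $q(r\zeta)$ are $O(r^n)$. Plancherel's theorem now gives
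\begin{align*}
\|\chi u\|_\omega^2\le C\int\chi u\cdot T(\chi u)\,dv+C\int_I\|K_{1,t}*(\chi u)\|^2_\omega\,\frac{dt}t+Cr^n.
\end{align*}
Inserting the two preceding estimates and absorbing $\|\chi u\|_\omega$, we get
\begin{align*}
\|\chi u\|_\omega^2\le C\tau/r+Cr\|\chi'u\|_\omega^2.
\end{align*}
Iterate this $n$ times along a fixed chain of nested cutoffs, the first of which equals $1$ on $D_{3/2}$. For the last cutoff use the trivial bound $\|\chi'u\|_\omega\le C$. For the first we conclude that $\|\chi u\|_\omega^2\le C\tau/r\le C\tau^{1/2}$.

Put $g:=\bar L^{-1}L_r*u$. Then $u-g=\bar L^{-1}Tu$ and $|q(r\zeta)|\le C\omega(\zeta)$, so
\begin{align}\label{eq:g}
|D^kg|\le C_kr^{-k},\qquad\|u-g\|_{L^2(D_{5/4})}\le C\tau^{1/4}.
\end{align}
Take $\phi\ge0$ supported in $D_{5/4}$ and equal to $1$ on $D_1$. We have
\begin{align*}
\int\phi\,\bar L\Big[\frac w\eta-g\Big]d\nu=\int\phi\Big(\bar L\Big[\frac w\eta\Big]-\frac w\eta\cdot\bar Lg\Big)d\nu+\int\phi\,\bar Lg\cdot\Big(g-\frac w\eta\Big)d\nu.
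\end{align*}
The first term on the right is $O(\tau/r)$ by \eqref{eq:quad} and \eqref{eq:moll}. By \eqref{eq:e} and \eqref{eq:moll}, the second equals $\int\phi\,\bar Lg\cdot(g-u)\,dv+O(\tau/r)$. Hence, with $\sigma:=r^{12}$,
\begin{align}\label{eq:L2}
\int_{\{|v|\le1\}}\Big|\frac w\eta-g(v)\Big|^2d\nu\le C\tau^{1/4}=C\sigma^{m+2}.
\end{align}

\smallskip
\emph{Step 4: a pointwise bound.}
By \eqref{eq:point}, $h_\theta=O(\eta^2)$ on $P(S)\cap D_3$. By \eqref{eq:net} and \eqref{eq:constraint}, the same holds on $D_2$. We apply the interpolation inequality
\begin{align*}
\sup_{D_1}|\nabla h|\le C\Big(l^{-1}\sup_{D_2}|h|+l^n\sup_{D_2}|D^{n+1}h|\Big)\qquad(0<l\le1)
\end{align*}
with $l=r\theta$. By \eqref{eq:constraint}, it gives $|\nabla h_\theta|\le C(\eta^2r^{-4}+\eta r^n)\le C\eta^2r^{-4}$ on $D_1$.

Let $(v,w)\in S\cap B(0,\theta)$. The ball of radius $\sigma$ around this point has measure comparable to $\sigma^m$. By \eqref{eq:L2}, it contains a point $(\tilde v,\tilde w)\in S$ with $|\tilde w/\eta-g(\tilde v)|\le C\sigma$. Put $z:=(w-\tilde w)/\eta$.

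Write \eqref{eq:point} with $t=\theta$ at both points, and subtract. The two values of $h_\theta$ differ by at most $C\eta^2r^{-4}\sigma=C\eta^2r^8$. Replacing $K_{2,\theta}(v'-v)$ by $K_{2,\theta}(v'-\tilde v)$ costs at most $C\eta^2\sigma/\theta$. Using \eqref{eq:e} as well, we obtain
\begin{align*}
\Big(\int K_2\Big)[z]-2z\cdot J=O(r^8),\qquad J:=\int K_{2,\theta}(v'-\tilde v)\,\frac{w'-\tilde w}\eta\,d\nu(v',w').
\end{align*}
By \eqref{eq:L2}, the choice of $(\tilde v,\tilde w)$ and \eqref{eq:e},
\begin{align*}
J=\int K_{2,\theta}(v'-\tilde v)\big(g(v')-g(\tilde v)\big)\,dv'+O(\sigma).
\end{align*}
As $K_2$ is even, \eqref{eq:g} gives $|J|\le C(\theta^2r^{-2}+\sigma)\le Cr^4$. Since $-\int K_2$ is positive definite, it follows that $|z|\le Cr^4$.

Thus $|w/\eta-g(v)|\le Cr^4$ on $S\cap B(0,\theta)$. In particular $|g(0)|\le Cr^4$, because $0\in S$. On $D_\theta$, the function $g$ is within $C\theta^2r^{-2}=Cr^4$ of its first-order Taylor polynomial. So $S\cap B(0,\theta)$ lies within $C\eta r^4=Cr\eta\theta$ of the graph of the linear map $\eta Dg(0)$. This is \eqref{eq:goal}.
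\end{proof}

\section{Projections}\label{s:proj}

The following lemma is a form of the Marstrand--Mattila rectifiability criterion in which the flatness is small but need not tend to zero. Compare \cite[Chapter 16]{Mat95} and \cite[Section 5]{Pre87}. We prove the version that we need.

\begin{lemma}\label{lem:proj}
There is $\varepsilon_m>0$ with the following property. Let $G$ be $(\frac12,R)$-almost uniform for $\mu$, with $s=m$, and let $F\subset G$ be compact with $\mu(F)>0$. Suppose that, for some $r_0>0$, the set $G$ is $\varepsilon_m$-flat at $(a,r)$ for all $a\in F$ and $r<r_0$. Then $F$ contains a Lipschitz image of a compact subset of $\R^m$ that has positive $\mu$ measure.
\end{lemma}

\begin{proof}
Let $\gamma>0$ be small. After rescaling at a density point of $F$, we may assume that $0\in F$, that $R,r_0>10$, and that $\mu(B(0,10)\setminus F)\le\gamma^2$.

Let $V_0$ be an approximating plane at $(0,1)$. Extend the coordinate functionals of an Auerbach basis of $V_0$ by the Hahn--Banach theorem. This gives a linear map $\pi:X\to\R^m$ with $|\pi x|_\infty\le\|x\|$ and $\pi(V_0\cap B(0,1))\supset Q:=[-\frac1m,\frac1m]^m$.

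Put $Z(v,t):=\{x\in B(0,10):|\pi x-v|_\infty\le t\}$. Call $v\in Q$ \emph{good} if
\begin{align*}
\mu(Z(v,t))\le Mt^m\quad\text{and}\quad\mu(Z(v,t)\setminus F)\le\gamma t^m\qquad\text{for all }t>0.
\end{align*}
By the weak-type maximal inequality, we can fix $M=M(m)\ge1$ and $\gamma<2^{-m-1}$ so that the good points have positive Lebesgue measure. Set $\kappa:=4^{-m-2}/M$ and $\varepsilon=\varepsilon_m:=\kappa/4$. A good point $v$ has the following two properties.

\smallskip
(a) \emph{If $a\in F\cap B(0,3)$, $r\le6$ and $|\pi a-v|_\infty\le\kappa r$, then $|\pi y|_\infty\ge\kappa\|y\|$ for all $y$ in an approximating plane at $(a,r)$.}

Suppose that a unit vector $y$ violates this. For each integer $0\le j\le1/(4\kappa)$, choose $x_j\in G$ within $\varepsilon r$ of $a+4j\kappa ry$. The balls $B(x_j,\kappa r)$ are disjoint and lie in $Z(v,4\kappa r)$. Hence $(\kappa r)^m/(8\kappa)\le M(4\kappa r)^m$, contrary to the choice of $\kappa$.

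\smallskip
(b) \emph{If $\pi y=v$, $\|y\|\le4$ and $\dist(y,G)<t\le1$, then $\dist(y,F)\le2t$.}

Otherwise $Z(v,2t)\setminus F$ contains a ball of radius $t$ centered in $G$. This gives $t^m/2\le\gamma(2t)^m$, which is false.

\smallskip
Let $v$ be good. By flatness at $(0,1)$ and (b), there is $a_1\in F$ with $\|a_1\|\le1+2\varepsilon$ and $|\pi a_1-v|_\infty\le\kappa/2$. Suppose that $a_k\in F\cap B(0,3)$ satisfies $|\pi a_k-v|_\infty\le\kappa2^{-k}$. By (a), the approximating plane at $(a_k,2^{-k})$ contains a vector $y$ with $\|y\|\le2^{-k}$ and $\pi(a_k+y)=v$. By flatness and (b), there is $a_{k+1}\in F$ within $2\varepsilon2^{-k}$ of $a_k+y$. Then
\begin{align*}
|\pi a_{k+1}-v|_\infty\le\kappa2^{-k-1},\qquad\|a_{k+1}-a_k\|\le(1+2\varepsilon)2^{-k}.
\end{align*}
The sequence stays in $B(0,3)$ and converges to a point $f(v)\in F$ with $\pi f(v)=v$.

Let $v'$ be another good point, and put $r:=\|f(v)-f(v')\|\le6$. Flatness at $(f(v),r)$ and (a) give
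\begin{align*}
|v-v'|_\infty\ge\kappa(1-\varepsilon)r-\varepsilon r\ge\kappa r/2.
\end{align*}
So $f$ is Lipschitz, and it extends to the closure of the set of good points. Its image has positive $\HH^m$ measure, because $\pi\circ f$ is the identity. The lower mass bound and the $5r$-covering lemma give $\mu\ge c\HH^m$ on $G$, which completes the proof.
\end{proof}

\section{Conclusion}\label{s:conc}

We begin with a reduction. Suppose that $0<\Theta^{*s}(\mu,\cdot)\le(1+\delta)\Theta_*^s(\mu,\cdot)<\infty$ on a Borel set $A$ of positive measure. Then $A$ is covered by countably many Borel sets, indexed by positive rationals $c$ and $R$, on each of which $|\mu(B(a,r))/(cr^s)-1|\le2\delta$ for all $r\le R$. After multiplying $\mu$ by a constant, we therefore find a compact $(2\delta,R)$-almost uniform set $G\subset A$ of positive measure.

\begin{proof}[Proof of Theorem \ref{thm:marstrand}]
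If the conclusion failed for every $\delta$, the reduction and Corollary \ref{cor:close} would produce an $s$-uniform measure. This contradicts Proposition \ref{prop:flat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:preiss}]
Since the upper density is finite almost everywhere, $\mu\ll\HH^m$. This settles the case $m=d$, so let $m<d$. Suppose that $\mu$ is not rectifiable. By exhaustion, some Borel set of positive measure meets every Lipschitz image of a subset of $\R^m$ in a $\mu$-null set. Choose $G$ inside this set as above, with a core $G_1$. We show that, for small $\delta$, a compact subset of $G_1$ satisfies the hypotheses of Lemma \ref{lem:proj}. This will be a contradiction.

Let $\varepsilon'\le\varepsilon_m$ be given by Lemma \ref{lem:holes} for $\varepsilon_m/2$. Let $\eta_0$ and $\theta_0$ be given by Proposition \ref{prop:improve} for $\varepsilon'/6$. Take $\delta$ so small that Corollary \ref{cor:close} applies to $G$ with $\gamma=\eta_0\theta_0/100$, and let $r_0$ be the resulting radius.

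We first claim that, if $\delta$ is small enough, there are $t<r_0$ and a compact set $F\subset G_1$ of positive measure such that
\begin{align}\label{eq:start}
\beta_G(a,t)\le\eta_0/4\qquad\text{for all }a\in F.
\end{align}
Otherwise, take a sequence of counterexamples with $\delta\to0$. Rescale each of them at a density point of $G_1$, so strongly that $r_0\to\infty$ and Lemma \ref{lem:compact} applies to both $G$ and $G_1$. Along a subsequence, both sets converge to the support $S$ of an $m$-uniform measure. By Proposition \ref{prop:flat}, there are $b\in S$ and $t>0$ with $\beta_S(b,2t)<\eta_0/20$. Far along the sequence, the set $F=G_1\cap B(b,\eta_0t/20)$ has positive measure and satisfies \eqref{eq:start}. This proves the claim.

Next, suppose that $a\in G_1$, $r<r_0$ and $\beta_G(a,2r)\le\eta_0/4$. The support $S$ that approximates $(G-a)/r$ in Corollary \ref{cor:close} has $\beta_S(0,1)\le\eta_0$. By Proposition \ref{prop:improve}, $\beta_S(0,\theta_0)\le\eta_0/10$, and hence $\beta_G(a,\theta_0r/2)\le\eta_0/4$. By induction, \eqref{eq:start} holds at all the scales $(\theta_0/4)^kt$. It follows that
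\begin{align*}
\beta_G(a,r)\le\eta_0/\theta_0<\varepsilon'/6\qquad(a\in F,\ r\le t).
\end{align*}

Finally, let $a\in F$ and $r<t/3$. Let $V$ attain $\beta_G(a,3r)$, and let $S$ approximate $(G-a)/r$. Then $S\cap B(0,2)\subset N(V,\varepsilon')$, so Lemma \ref{lem:holes} gives $V\cap B(0,1)\subset N(S,\varepsilon_m/2)$. Therefore $G$ is $\varepsilon_m$-flat at $(a,r)$, as required.

The statement about sets follows by taking $\mu=\HH^m|_E$ and using Theorem \ref{thm:known}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
By Theorem \ref{thm:known}, (1) implies (2), and (2) clearly implies (3). Suppose that (3) holds and (1) fails, and put $\mu:=2^{-m}\HH^m|_E$. By exhaustion, Theorem \ref{thm:known} and Egorov's theorem, there is a compact, strongly $(2\delta,R)$-almost uniform set $G$ of positive measure that meets every Lipschitz image of a subset of $\R^m$ in a null set. Let $G_1$ be a core of $G$. If $\delta$ is small, Corollary \ref{cor:close} and Proposition \ref{prop:reflect} show that $G$ is $\varepsilon_m$-flat at $(a,r)$ for all $a\in G_1$ and $r<r_0$. This contradicts Lemma \ref{lem:proj}.
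\end{proof}

\end{document}
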